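\documentclass[aps,pre,onecolumn,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Correlation inequality approach to the disordered Bose-Hubbard model:\\ the exact Mott boundary at strong coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the boundary between Mott insulator (MI) and Bose glass (BG) in the Bose-Hubbard model with bounded on-site disorder.
A conjecture going back to Fisher \emph{et al.} states that the gap closes exactly when the disorder bound $\Delta$ reaches $E_{g/2}$, the smaller of the clean particle and hole gaps.
We prove it for all hoppings below a threshold that depends only on dimension and filling: for every $\Delta<E_{g/2}$ the gap of a large sample converges almost surely to $E_{g/2}-\Delta$.
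This fixes the boundary to all orders of a convergent hopping series, including the tip of the lobe at strong disorder.
The main tool is an inequality for bosonic Green functions in an arbitrary potential.
At larger hopping the conjecture remains open, but the inequality shows that the mean-field lobe narrowed by $\Delta$ is always gapped, that the whole clean lobe survives weak disorder, and that the conjectured gap is a lower bound up to $O(d^{-1/2})$ in high dimension $d$.
\end{abstract}
\maketitle

\section{Introduction}

Ultracold bosons in optical lattices allow interaction and disorder to be tuned separately \cite{Greiner,Fallani}.
Disorder inserts a gapless insulator, the Bose glass (BG), between the Mott insulator (MI) and the superfluid (SF) \cite{Fisher}.
The SF-BG transition is within reach of experiment \cite{Meldgin} and of quantum Monte Carlo (QMC) simulation \cite{Gurarie}.
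The MI-BG transition is governed by regions too rare to occur in any feasible sample, so its position has to come from theory.

There are two kinds of prediction for the disordered Bose-Hubbard model (BHM).
The first comes from approximation schemes, such as mean-field theory \cite{Krutitsky}, the renormalization group \cite{Kruger} and hopping expansions of disorder-averaged Green functions \cite{Wang,Souza}.
In particular, Wang, Zhang and Jiang \cite{Wang} obtained a boundary from the averaged Ginzburg-Landau action at second order in the hopping.
The second is the rare-region argument \cite{Fisher,FM}. Large regions of nearly uniform potential close the gap once the disorder bound $\Delta$ exceeds $E_{g/2}$, the smaller of the clean particle and hole gaps.
The converse, that the gap stays open for all $\Delta<E_{g/2}$, is a conjecture \cite{Fisher,Weichman,Pollet}, and the accepted phase diagrams rest on it \cite{FM,Gurarie}.
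Its strongest support is the theorem of inclusions \cite{Pollet,Gurarie}, by which the gap must close through rare regions that imitate some regular potential.
That argument does not show that the uniform potential is the first to do so.
Other candidates are close: at the tip of the disordered lobe, every mixture of the two extreme potentials is exactly as unstable as the uniform one in mean-field theory.

Rigorous results have not reached the boundary.
General perturbation theory gives a gap deep inside a lobe \cite{Yarotsky06}.
Fern\'andez, Fr\"ohlich and Ueltschi located the edge of a clean lobe to first order in the hopping, with at most two bosons per site \cite{FFU}.
Worldline bounds give Mott gaps for hard-core bosons in a staggered potential \cite{ALSSY} and for the fermionic Hubbard model \cite{Grover}.
The mean-field energy of the clean BHM is exact at infinite coordination number \cite{FPP}, and its phase diagram is now established \cite{FLPP}.

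In this work we prove the conjecture for hoppings up to a threshold that does not depend on the disorder or on the chemical potential.
Like Ref.~\cite{Wang} we study the quadratic coefficient of the Ginzburg-Landau action, but we bound it for each sample instead of averaging.
A hopping expansion alone is not enough, because near the tip a particle-hole pair can cost as little as the hopping energy.
We handle such pairs with a correlation inequality that holds at any coupling.

Section II defines the model and states the conjecture.
Section III derives the inequality and a criterion for the Mott phase.
Section IV gives bounds on the boundary at all couplings (Theorem~\ref{thm:all}), then the exact boundary (Theorem~\ref{thm:main}), and compares them with earlier results.
Section V concludes. Two longer calculations are placed in the appendices.

\section{The Model}

We take the on-site repulsion $U$ as the unit of energy and write $\hat H=\hat H_0+\hat H_1$ with
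\begin{equation}
\hat H_0=\sum_i\Big[\tfrac12\hat n_i(\hat n_i-1)-\mu_i\hat n_i\Big],\qquad
\hat H_1=-\sum_{i,j}t_{ij}\hat a_i^\dagger\hat a_j .
\end{equation}
The lattice is a $d$-dimensional torus of side $L\ge3$, with $N_S$ sites and coordination number $Z=2d$.
The hopping matrix $T=(t_{ij})$ equals $t>0$ on nearest neighbors and vanishes otherwise.
We also use the same Hamiltonian on subgraphs.
In the random model $\mu_i=\mu+\delta\mu_i$, where the $\delta\mu_i$ are independent and identically distributed.
Their support lies in $[-\Delta,\Delta]$ and contains both endpoints, as for the usual box distribution.

Fix a filling $n\ge1$.
We call a system \emph{Mott} if its ground state in Fock space is unique and has $nN_S$ particles.
Let $E_N$ be the lowest energy with $N$ particles. The particle and hole gaps are
\begin{equation}
\lambda_\pm=E_{nN_S\pm1}-E_{nN_S}.
\end{equation}
Adding a constant $\zeta$ to all $\mu_i$ leaves the eigenvectors unchanged and replaces $\lambda_\pm$ by $\lambda_\pm\mp\zeta$.
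On the clean torus we can therefore write $\lambda_+=\mu_+^L-\mu$ and $\lambda_-=\mu-\mu_-^L$, and we call the smaller of these $E^L_{g/2}$.
We drop the superscript for the limits $L\to\infty$.
The conjecture is that the disordered lobe is given by $\Delta<E_{g/2}$, that is,
\begin{equation}
\mu_-(t)+\Delta<\mu<\mu_+(t)-\Delta. \label{conj}
\end{equation}

In the atomic limit this is immediate, since a single site is Mott exactly for $n-1<\mu<n$.
Its static response to a source coupled to $\hat a$ is
\begin{equation}
\frac1{g(\mu)}=\frac{n+1}{n-\mu}+\frac{n}{\mu-n+1},\qquad
g(\mu)=2n-\mu-\frac{n(n+1)}{\mu+1}. \label{g}
\end{equation}
The function $g$ is strictly concave for $\mu>-1$, with simple zeros at $n-1$ and $n$.

Below, $c$ and $C$ are positive constants that may change from line to line.
Unless stated otherwise they depend only on $n$ and $d$.

\section{Correlation inequality approach}

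Let the hoppings be nonnegative and connect the graph, and let the $\mu_i$ be arbitrary.
By the Perron-Frobenius theorem each particle-number sector has a unique ground state $\Omega_N$, with strictly positive components in the occupation basis.
For a space-time point $x=(i,\tau)$ put $\hat a_x=e^{\tau\hat H}\hat a_ie^{-\tau\hat H}$ and $\hat a^\dagger_x=e^{\tau\hat H}\hat a^\dagger_ie^{-\tau\hat H}$.
For lists $X,Y$ of equally many points define
\begin{equation}
G(X|Y)=\langle\Omega_N|\hat T\prod_{x\in X}\hat a_x\prod_{y\in Y}\hat a_y^\dagger|\Omega_N\rangle\ge0 .
\end{equation}
Here $\hat T$ orders the times, and operators at equal times keep some fixed order.

\subsection{Switching inequalities for Green functions}

\begin{lemma}\label{lem:switch}
Split $X$ into $X_1,X_2$ and $Y$ into $Y_1,Y_2$, with $|X_1|=|Y_1|$. Then
\begin{equation}
G(X|Y)\le G(X_1|Y_1)G(X_2|Y_2)+\sum_{x\in X_1}\sum_{y\in Y_2}G(x|y)\,G(X\setminus x|Y\setminus y). \label{sw1}
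\end{equation}
Moreover,
\begin{equation}
\big|G(x,x'|y,y')-G(x|y)G(x'|y')\big|\le G(x|y')G(x'|y). \label{sw2}
\end{equation}
\end{lemma}

The upper half of Eq.~(\ref{sw2}) is an analogue of the Lebowitz inequality \cite{Lebowitz}.
The proof combines three known devices: path switching for dimers \cite{Kuo,ALW}, the representation of quantum spins by perfect matchings \cite{BG}, and a block construction of Simon-Griffiths type \cite{SG}.

\begin{proof}
\emph{Matchings.}
Take a bipartite graph with nonnegative edge weights.
Let $W(X|Y)$ be the total weight of its perfect matchings after the black vertices $X$ and the white vertices $Y$ are deleted, and suppose $W_0=W(\emptyset|\emptyset)>0$.
We first prove both inequalities for $G=W/W_0$.

Superpose two matchings counted by $W(X|Y)W_0$.
Each $x\in X$ starts an alternating path whose first and last edges belong to the second matching.
This path has odd length, so it ends in $Y$.
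Exchanging the two matchings along it transfers its endpoints from one deleted set to the other.
The exchange preserves the superposition and the product of the weights, and it is reversible.
If all paths from $X_1$ end in $Y_1$, exchange along all of them.
Otherwise exchange along the first path from $X_1$ that ends in $Y_2$.
This maps the terms on the left of Eq.~(\ref{sw1}) injectively to terms on the right.

The case $|X_1|=|X_2|=1$ is the upper half of Eq.~(\ref{sw2}).
For the lower half, superpose two matchings counted by $W(x|y)W(x'|y')$.
By parity the path from $x'$ ends at $y'$ or at $x$.
The exchange gives a term of $W(x,x'|y,y')W_0$ in the first case and of $W(x'|y)W(x|y')$ in the second.

\emph{Hard-core bosons.}
Consider hard-core bosons $\sigma_u^\pm$ with nonnegative hoppings on a connected graph and any potential.
The sector ground state is obtained by long imaginary-time evolution of one configuration, which we create from the vacuum with operators $\sigma^+$.
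By Trotter's formula, $G(X|Y)$ is then a limit of ratios of vacuum expectations.
Each is a product of insertions $\sigma^\pm_u$, hopping factors $1+q\sigma_u^+\sigma_v^-$ with $u\neq v$, and diagonal factors $q^{\hat n_u}$, with various $q>0$.

Give every factor and every possible insertion its own index $k$, increasing with time.
Give each site a chain $w_1b_1w_2b_2\cdots$ of white and black vertices, ending with a black one.
Read the site as occupied on the edge $b_kw_{k+1}$ if that edge is used, and as occupied on $w_kb_k$ if that edge is unused.
Beyond both ends it is empty.
A vertex matched inside its chain leaves the occupation unchanged.
A white vertex that is deleted, or matched outside its chain, acts as $\sigma^+$. Such a black vertex acts as $\sigma^-$.
Hence a hopping factor is an edge of weight $q$ from $w_k$ on chain $u$ to $b_k$ on chain $v$.
A diagonal factor is a weight on $b_kw_{k+1}$, and an insertion is a deleted vertex.
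The ratios are thus of the form $W(X|Y)/W_0$, and the inequalities pass to the limit.

\emph{Soft-core bosons.}
Replace site $i$ by $M$ hard-core sites, with total particle number $\hat n_i$ and $S_i^\pm=\sum_\alpha\sigma_{i\alpha}^\pm$. Let
\begin{equation}
\hat H_M=-\frac1M\sum_{i,j}t_{ij}S_i^+S_j^--\frac12\sum_iS_i^+S_i^-+\sum_i\Big(\frac M2-\mu_i\Big)\hat n_i .
\end{equation}
This is a hard-core model of the kind just treated.
Every point occurs once in each term of Eqs.~(\ref{sw1}) and (\ref{sw2}), so they also hold for the insertions $S_i^\pm/\sqrt M$.
The sector ground state is unique and positive, hence symmetric within each block.
On the symmetric state with $k$ particles,
\[
S^+S^-|k\rangle=k(M-k+1)|k\rangle,\qquad M^{-1/2}S^+|k\rangle=\sqrt{(k+1)(1-k/M)}\,|k+1\rangle .
\]
The on-site energy is therefore exactly $\frac12k(k-1)-\mu_ik$.
Only finitely many finite-dimensional sectors enter $G$, and $M\to\infty$ gives the BHM.
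\end{proof}

A first consequence is that $\lambda_\pm$ control the whole spectral gap.

\begin{corollary}\label{cor}
A connected system is Mott if and only if $\lambda_+>0$ and $\lambda_->0$. Its spectral gap is then $\min(\lambda_+,\lambda_-)$.
\end{corollary}

\begin{proof}
Necessity is clear.
Put $x=x'=(i,\tau)$ and $y=y'=(i,0)$ in Eq.~(\ref{sw2}), so that $G(x,x|y,y)\le2G(x|y)^2$.
Since $\langle\Omega_{N+2}|(\hat a_i^\dagger)^2|\Omega_N\rangle>0$, the limit $\tau\to\infty$ gives $E_{N+2}-E_N\ge2(E_{N+1}-E_N)$.
Thus $E_N$ is convex in $N$; see Ref.~\cite{Wei} for a related result based on stable polynomials.
If $\lambda_\pm>0$, all sectors with $N\ne nN_S$ therefore lie at least $\min(\lambda_+,\lambda_-)$ higher.

For $N=nN_S$, let $O$ be a number-conserving monomial.
Apply Eq.~(\ref{sw1}) with $O^\dagger$ at time $\tau$ as the first group and $O$ at time $0$ as the second.
In the sum, the first factor propagates with $N+1$ particles and the second with $N-1$.
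So the truncated correlation of $O$ decays at least as fast as $e^{-(\lambda_++\lambda_-)\tau}$.
The vectors $O\Omega_N$ span the sector, so its excitations cost at least $\lambda_++\lambda_-$.
\end{proof}

\subsection{Susceptibility of the disordered BHM}

For a Mott system with ground energy $E$, the static susceptibility is
\begin{equation}
\chi_{ij}=\int_{-\infty}^{\infty}d\tau\,G(i,\tau|j,0)
=\langle\hat a_i(\hat H-E)^{-1}\hat a_j^\dagger\rangle+\langle\hat a_j^\dagger(\hat H-E)^{-1}\hat a_i\rangle. \label{chi}
\end{equation}
It is symmetric and positive definite, with nonnegative entries.
Its inverse $\Gamma=\chi^{-1}$ is the quadratic coefficient of the static Ginzburg-Landau action of the given sample.

Equation~(\ref{chi}) has two simple consequences.
First, on a connected graph $\chi$ diverges whenever $\lambda_+$ or $\lambda_-$ tends to zero, because $\langle\Omega_{N+1}|\hat a_i^\dagger|\Omega_N\rangle>0$ for all $N$.
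Second, let $\chi^{(\zeta)}$ be the susceptibility after a uniform shift $0\le\zeta<\lambda_+$.
Comparing the spectral sums term by term gives, for every real vector $f$,
\begin{equation}
\langle f,\chi^{(\zeta)}f\rangle\le\frac{\lambda_+}{\lambda_+-\zeta}\langle f,\chi f\rangle. \label{shift}
\end{equation}
The same holds for downward shifts with $\lambda_-$.

Now let $\hat H(s)=\hat H'-s\sum_{kl}B_{kl}\hat a_k^\dagger\hat a_l$, where $B$ is real and symmetric with nonnegative off-diagonal entries.
Suppose that $\hat H(s)$ is connected and Mott. First-order perturbation theory gives
\[
\partial_sG(x|y)=\sum_{kl}B_{kl}\int_{-\infty}^\infty d\tau'\,\big[G(x,x'|y,y')-G(x|y)G(x'|y')\big],
\]
with $x'=(l,\tau')$ and $y'=(k,\tau')$ in normal order.
We insert Eq.~(\ref{sw2}) and integrate over the time of $x$.
With $|B|$ the matrix of absolute values, the result is
\begin{equation}
|\partial_s\chi_{ij}|\le(\chi|B|\chi)_{ij}. \label{diff}
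\end{equation}
As for classical ferromagnets \cite{GJ}, this inequality can be integrated.

\begin{lemma}\label{lem:glue}
Let $\hat H'$ be Mott, possibly on a disconnected graph, with inverse susceptibility $\Gamma'$.
Suppose that $\hat H(1)$ is connected and that $\Gamma'-|B|$ is positive definite.
Then $\hat H(1)$ is Mott, and $\chi\le(\Gamma'-|B|)^{-1}$ entrywise.
\end{lemma}

\begin{proof}
The eigenvalues of $\chi(0)|B|$ are real and less than one.
Its entries are nonnegative, so its spectral radius is less than one.
For $0\le s\le1$ the matrix
\[
\bar\chi(s)=(\Gamma'-s|B|)^{-1}=\sum_{k\ge0}\big(s\chi(0)|B|\big)^k\chi(0)
\]
is therefore finite and entrywise nonnegative, and it solves $\partial_s\bar\chi=\bar\chi|B|\bar\chi$.
The gaps $\lambda_\pm(s)$ are continuous and positive at $s=0$.
While they stay positive, Eq.~(\ref{diff}) gives, entrywise,
\[
\partial_s(\chi-\bar\chi)\le(\chi-\bar\chi)|B|\chi+\bar\chi|B|(\chi-\bar\chi).
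\]
Gronwall's inequality for the positive part yields $\chi\le\bar\chi$.
So $\chi$ stays bounded, and neither gap can reach zero for $s\le1$.
\end{proof}

We may thus cut the lattice into pieces, treat each piece exactly, and restore the cut bonds at mean-field level.
This can only underestimate the Mott phase.

\section{Phase Boundary}

\subsection{Mean-field result}

For $Zt<J_n=2n+1-2\sqrt{n(n+1)}$ the equation $g(\mu)=Zt$ has the two solutions
\begin{equation}
\mu_\pm^{MF}=n-\tfrac12-\tfrac12Zt\pm\tfrac12\sqrt{1-2(2n+1)Zt+Z^2t^2},
\end{equation}
which are the edges of the clean mean-field lobe \cite{Fisher}.

\begin{theorem}\label{thm:all}
Let $|\mu_i-\mu|\le\Delta<\Delta_0$ for all $i$.
Then the system is Mott, with spectral gap at least $\Delta_0-\Delta$, in each of the following cases.

(a) $Zt<J_n$ and $\Delta_0=\min(\mu_+^{MF}-\mu,\ \mu-\mu_-^{MF})$.

(b) The clean system is Mott at $(t,\mu)$ and
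\[
\Delta_0=\frac{\mu_+^L-\mu_-^L}{4n-2Zt-\mu_+^L-\mu_-^L}\,E^L_{g/2}.
\]

(c) $Zt<J_n$ is fixed, $Z$ is large, and $\Delta_0=E^L_{g/2}-CZ^{-1/2}$, where $C$ depends only on $n$ and $Zt$.
\end{theorem}

\begin{proof}
It suffices to show that the system is Mott.
The bound on the gap then follows from Corollary~\ref{cor} by adding uniform shifts $|\zeta|<\Delta_0-\Delta$.

(a) Take $\hat H'=\hat H_0$ and $B=T$ in Lemma~\ref{lem:glue}.
The matrix $\diag g(\mu_i)-T$ is positive definite because $g(\mu_i)>Zt$.

(b) Take for $\hat H'$ the clean system, and $B=\diag(\mu_i-\mu)$.
We need $\|\chi\|\le1/\Delta_0$ for the clean system.
Its susceptibility is translation invariant with nonnegative entries, so the norm is attained on the uniform mode $\hat A=N_S^{-1/2}\sum_i\hat a_i$.
This mode obeys the sum rule
\begin{equation}
\langle\hat A(\hat H-E)\hat A^\dagger\rangle+\langle\hat A^\dagger(\hat H-E)\hat A\rangle=\langle[\hat A,[\hat H,\hat A^\dagger]]\rangle=2n-\mu-Zt. \label{sumrule}
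\end{equation}
At $\bar\mu=(\mu_+^L+\mu_-^L)/2$ both gaps equal $\lambda=(\mu_+^L-\mu_-^L)/2$, so there $\|\chi\|\le(2n-\bar\mu-Zt)/\lambda^2$.
By Eq.~(\ref{shift}), moving from $\bar\mu$ to $\mu$ multiplies this bound by $\lambda/E^L_{g/2}$, which gives $1/\Delta_0$.

(c) In this part constants depend only on $n$ and $Zt$.
By (a) it is enough to show that $\mu_+^L\le\mu_+^{MF}+CZ^{-1/2}$, and likewise at the lower edge.
At the center of the mean-field lobe, (a) and Eq.~(\ref{sumrule}) give $\sum_j\langle\hat a_i^\dagger\hat a_j\rangle=\langle\hat A^\dagger\hat A\rangle\le2n/\lambda_-\le C$ in the clean system.
All terms of the sum are nonnegative, so the hopping energy per site is at least $-Ct$.
Hence, for every $\mu$, $E_{nN_S}/N_S$ lies at most $Ct$ below the atomic energy of $|n\rangle$.

At $\mu=\mu_+^{MF}+\eta<n$, put every site in the state $\sqrt{1-\epsilon}\,|n\rangle+\sqrt\epsilon\,|u\rangle/\|u\|$, with
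\[
|u\rangle=\frac{\sqrt{n+1}}{n-\mu}|n+1\rangle+\frac{\sqrt n}{\mu-n+1}|n-1\rangle .
\]
Relative to $|n\rangle$, its energy per site is $\epsilon[g-Zt(1-\epsilon)]/(g\|u\|)^2$.
Here $g\|u\|\le1$ and $Zt-g\ge c\eta$, so the choice $\epsilon=(Zt-g)/2Zt$ gives at most $-c\eta^2$.
The clean system is therefore not Mott once $\eta^2>Ct$, and $t=O(1/Z)$.
The lower edge is treated in the same way.
\end{proof}

Part (a) shows that mean-field theory bounds the lobe from inside, provided it is applied to the least favorable site and not to the disorder average.
For $\Delta=0$, $n=1$ and $d=3$ it proves that the lobe extends at least to $t=0.0285$.
The QMC value for the tip is $0.0341$ \cite{Capogrosso}.

\subsection{Beyond mean field}

\begin{theorem}\label{thm:main}
There is a $t_0>0$, depending only on $n$ and $d$, such that the following holds for $0<t\le t_0$.

(a) The limits $\mu_\pm(t)$ exist and are given by convergent power series in $t$.

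(b) For every $L\ge3$ and every potential with $\mu_-^L<\mu_i<\mu_+^L$ for all $i$, the system is Mott and
\begin{equation}
\lambda_+\ge\mu_+^L-\max_i\mu_i,\qquad\lambda_-\ge\min_i\mu_i-\mu_-^L. \label{main}
\end{equation}

(c) In the random model with $2\Delta<\mu_+-\mu_-$, almost surely as $L\to\infty$,
\begin{equation}
\lambda_+\to\mu_+-\mu-\Delta,\qquad\lambda_-\to\mu-\mu_--\Delta .
\end{equation}
\end{theorem}

By Corollary~\ref{cor} the spectral gap tends to $E_{g/2}-\Delta$ throughout the region (\ref{conj}), and so it vanishes exactly at the edge of that region.

The proof cuts the lattice into pieces of two nontrivial kinds.
In the first, all sites lie near the same edge of the atomic lobe.
From now on $X$ denotes a nonempty connected set of bonds, $|X|$ is its number of bonds, and $i\in X$ means that $i$ is one of its sites.

\begin{lemma}\label{lem:cluster}
Let $\mu_*=n$ or $\mu_*=n-1$, let $|\mu_i-\mu_*|\le1/24$, and let $|t|\le c$.
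There are symmetric matrices $\Sigma_X$, supported on the sites of $X$, with the following properties.
Each depends only on the graph $X$ and, analytically, on $t$ and the $\mu_i$ with $i\in X$. It is real for real parameters, and
\begin{equation}
|(\Sigma_X)_{ij}|,\ |\partial_{\mu_k}(\Sigma_X)_{ij}|\le r_X\equiv(C|t|)^{\max(2,|X|)}. \label{rX}
\end{equation}
For real $\mu_i$ and $t>0$, a connected subgraph $\mathcal C$ is Mott if and only if
\begin{equation}
\Gamma_{\mathcal C}=\diag g(\mu_i)-T_{\mathcal C}+\sum_{X\subset\mathcal C}\Sigma_X \label{GammaC}
\end{equation}
is positive definite, where $T_{\mathcal C}$ is its hopping matrix. In that case $\Gamma_{\mathcal C}=\chi^{-1}$.
\end{lemma}

The second kind is a pair of neighbors near opposite edges.
Here the correction to mean-field theory is of order $t$ instead of $t^2$, and it has the favorable sign.

\begin{lemma}\label{lem:pair}
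Consider two coupled sites with $n-\mu_1$ and $\mu_2-n+1$ in $[c_1t,c_2t]$, where $0<c_1<c_2$ are fixed.
For small $t$ the pair is Mott, and
\begin{equation}
\Gamma=\begin{pmatrix}g(\mu_1)&-t\\-t&g(\mu_2)\end{pmatrix}+\Sigma_{\rm pair},\qquad
\langle f,\Sigma_{\rm pair}f\rangle\ge ct\|f\|^2,
\end{equation}
with $c$ depending on $n,c_1,c_2$.
\end{lemma}

These lemmas are proved in Appendices A and B.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a real vector $f$ let $\mathcal E=\sum_{\langle i,j\rangle}(f_i-f_j)^2$, each bond counted once, and let $\mathcal E_X$ be the same sum over the bonds of $X$.
The Cauchy-Schwarz inequality along a path gives, for $i,k\in X$,
\begin{equation}
(f_i-f_k)^2\le|X|\mathcal E_X,\qquad f_i^2\le2f_k^2+2|X|\mathcal E_X. \label{path}
\end{equation}
At most $Z^{2m}$ connected sets of $m$ bonds contain a given site, since each is traced by a closed walk of length $2m$.
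For small $t$ this implies
\begin{equation}
\sum_{X\ni k}|X|^4r_X\le Ct^2. \label{sum}
\end{equation}

\emph{The clean edges.}
Take a uniform potential $\mu$ near $\mu_*$, and let $\sigma_{X,i}=\sum_j(\Sigma_X)_{ij}$. Then
\begin{equation}
\langle f,\Sigma_Xf\rangle-\sum_{i\in X}\sigma_{X,i}f_i^2=-\tfrac12\sum_{i,j}(\Sigma_X)_{ij}(f_i-f_j)^2. \label{rowsum}
\end{equation}
With Eqs.~(\ref{path}) and (\ref{sum}) we obtain on the torus
\begin{equation}
\langle f,\Gamma f\rangle\ge\gamma_L(\mu)\|f\|^2+(t-Ct^2)\mathcal E,\qquad
\gamma_L(\mu)=g(\mu)-Zt+\sum_{X\ni i}\sigma_{X,i}. \label{gamma}
\end{equation}
By translation invariance $\gamma_L$ does not depend on $i$, and it is the eigenvalue of $\Gamma$ on constant vectors.
So the clean torus is Mott exactly when $\gamma_L(\mu)>0$.
Since $\gamma_L'=g'+O(t^2)$, the edges $\mu_\pm^L$ are the simple zeros of $\gamma_L$ near $n$ and $n-1$, and
\begin{equation}
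g(\mu_\pm^L)=Zt+O(t^2). \label{edges}
\end{equation}
Sets with fewer than $L$ bonds do not wind around the torus.
Thus $\gamma_L$ converges uniformly to a function analytic in $(\mu,t)$, and the implicit function theorem gives (a).

\emph{Cutting the lattice.}
Take a potential as in (b).
Concavity and Eq.~(\ref{edges}) give $g(\mu_i)\ge Zt-Ct^2$ for all $i$.
Call a site \emph{inert} if $g(\mu_i)\ge2Zt$.
For any other site, $\mu_i$ lies at a distance between $c_1t$ and $c_2t$ from $n$ or from $n-1$.
We call it \emph{particle-like} or \emph{hole-like} accordingly.

Choose a maximal family of disjoint pairs of neighbors, each with one particle-like and one hole-like site.
Let $\mathcal D$ be the set of paired and inert sites.
Let $S_+$ and $S_-$ be the remaining particle-like and hole-like sites.
By maximality, no bond joins $S_+$ to $S_-$.

Let $\hat H'$ keep the bonds inside $S_+$, the bonds inside $S_-$, and the bond of each pair.
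Let $B$ be the hopping matrix of all other bonds.
Let $\Gamma'$ be block diagonal, with Eq.~(\ref{GammaC}) on each component of $S_\pm$, the matrix of Lemma~\ref{lem:pair} on each pair, and $g(\mu_i)$ on each inert site.
For $\tilde\Gamma=\Gamma'-B$ we have
\begin{equation}
\langle f,\tilde\Gamma f\rangle=t\mathcal E+\sum_i[g(\mu_i)-Zt]f_i^2
+\sum_\pm\sum_{X\subset S_\pm}\langle f,\Sigma_Xf\rangle+\sum_{\rm pairs}\langle f,\Sigma_{\rm pair}f\rangle. \label{form}
\end{equation}

\emph{Positivity.}
By Lemma~\ref{lem:pair} and the definition of inert sites, the terms of Eq.~(\ref{form}) that belong to $\mathcal D$ add up to at least $ct\sum_{\mathcal D}f_i^2$.

On $S_+$ put $v_i=\mu_+^L-\mu_i\in(0,1)$, and evaluate $\sigma_{X,i}$ at the uniform potential $\mu_+^L$.
We eliminate $Zt$ using $\gamma_L(\mu_+^L)=0$. The terms that belong to $S_+$ then become
\begin{equation}
\sum_{i\in S_+}[g(\mu_i)-g(\mu_+^L)]f_i^2
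+\sum_{X\subset S_+}\Big[\langle f,\Sigma_Xf\rangle-\sum_{i\in X}\sigma_{X,i}f_i^2\Big]
-\sum_{X\not\subset S_+}\ \sum_{i\in X\cap S_+}\sigma_{X,i}f_i^2. \label{three}
\end{equation}
The first sum is at least $c\sum_{S_+}v_if_i^2$.

In the second sum, each entry of $\Sigma_X$ differs from its value at the uniform potential by at most $r_X\sum_{k\in X}v_k$.
By Eqs.~(\ref{path}) and (\ref{rowsum}), the modulus of each bracket is at most
\[
C|X|^4r_X\Big(\mathcal E_X+\sum_{k\in X}v_kf_k^2\Big).
\]

In the third sum, a contributing $X$ has a bond that leaves $S_+$.
This bond cannot end in $S_-$, so $X$ contains a site $k\in\mathcal D$.
By Eq.~(\ref{path}) the contribution of $X$ has modulus at most $C|X|^3r_X(\mathcal E_X+f_k^2)$.

The set $S_-$ is treated in the same way, with $v_i=\mu_i-\mu_-^L$.
Summing the errors with Eq.~(\ref{sum}), we find
\begin{equation}
\langle f,\tilde\Gamma f\rangle\ge(t-Ct^2)\mathcal E+(c-Ct^2)\sum_{i\in S_+\cup S_-}v_if_i^2+(ct-Ct^2)\sum_{i\in\mathcal D}f_i^2. \label{positive}
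\end{equation}
For $t\le t_0$ the matrix $\tilde\Gamma$ is therefore positive definite.
So are its diagonal blocks $\Gamma_{\mathcal C}$, and Lemmas~\ref{lem:cluster} and \ref{lem:pair} show that $\hat H'$ is Mott with inverse susceptibility $\Gamma'$.
Lemma~\ref{lem:glue} now shows that the full system is Mott, with $\chi\le\tilde\Gamma^{-1}$ entrywise.
Applying this to every uniform shift that keeps the potential inside $(\mu_-^L,\mu_+^L)$ gives Eq.~(\ref{main}). This proves (b).

\emph{Sharpness.}
The quantities $\lambda_\pm\pm\mu$ do not depend on $\mu$, so (b) gives the lower bounds in (c).
For the upper bound on $\lambda_+$ we make the rare-region argument of Refs.~\cite{Fisher,FM} quantitative.
Choose $\mu=\mu_+-\Delta-\eta$ with $\eta>0$ small.
For large $L$, every potential with values in $[\mu-\Delta,\mu+\Delta]$ satisfies $\tilde\Gamma\ge c\min(\eta,t)$ by Eq.~(\ref{positive}).
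Also $\sum_j|\tilde\Gamma_{ij}|e^{|i-j|}\le C$ by Eq.~(\ref{rX}).
The Combes-Thomas estimate \cite{CT} states that a symmetric matrix with these two properties has an exponentially decaying inverse, with constants fixed by the two bounds. Hence
\begin{equation}
0\le\chi_{ij}\le C_{\eta,t}\,e^{-c_{\eta,t}|i-j|} \label{decay}
\end{equation}
uniformly in $L$ and in the potential.

For the uniform potential $\mu_+-\eta$ we have $\sum_j\chi_{ij}=1/\gamma_L\ge c/\eta$.
By Eq.~(\ref{decay}), the normalized indicator $f$ of a large enough cube then satisfies $\langle f,\chi f\rangle\ge c/2\eta$.
Interpolate linearly between this potential and the sample.
Equations~(\ref{diff}) and (\ref{decay}) show that $\langle f,\chi f\rangle\ge c/4\eta$ whenever the sample is close enough to $\mu_+-\eta$ on a large enough concentric cube.
The required size and closeness do not depend on $L$, and the event has positive probability.
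The probability that it fails in all of order $L^d$ disjoint cubes is summable in $L$.
So almost surely $\|\chi\|\ge c/4\eta$ for all large $L$.

At the chemical potential $(\mu_++\mu_-)/2$, Eq.~(\ref{positive}) gives $\|\chi\|\le C_0$ for the same sample, with $C_0$ independent of $\eta$ and $L$.
The shift from there to $\mu$ is less than one.
Equation~(\ref{shift}) therefore gives $c/4\eta\le C_0(1+1/\lambda_+)$, with $\lambda_+$ taken at $\mu$.
Thus $\limsup_L(\lambda_++\mu)\le\mu_+-\Delta+O(\eta)$, and we let $\eta\to0$.
The argument for $\lambda_-$ is the same.
\end{proof}

We now compare with earlier results.
The first coefficients of the series in (a) were computed by Freericks and Monien \cite{FM}. With them the two branches of the boundary read
\begin{align}
\mu&=n-\Delta-Z(n+1)t+\Big[\tfrac12Zn(5n+4)-Z^2n(n+1)\Big]t^2+O(t^3),\\
\mu&=n-1+\Delta+Znt-\Big[\tfrac12Z(n+1)(5n+1)-Z^2n(n+1)\Big]t^2+O(t^3).
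\end{align}
Reference~\cite{FM} obtained this form by taking the uniform rare regions to be decisive.
Theorem~\ref{thm:main} proves that they are, and that no higher coefficient depends on the disorder.
The branches meet in a corner at $\mu_+-\mu_-=2\Delta$.
This tip lies in the range $t\le t_0$ when $\Delta$ is close enough to $1/2$.

The averaged theory of Ref.~\cite{Wang} gives a different boundary.
In the notation of that paper, where $a_2^{(0)}=1/g(\mu_i)$, it assigns to the MI the points with
\begin{equation}
1-Zt\,\overline{a_2^{(0)}}-Zt^2\,\overline{a_2^{(2)}}\Big/\,\overline{a_2^{(0)}}>0. \label{avg}
\end{equation}
Take box disorder with fixed $0<\Delta<1/2$, put $\mu+\Delta=n-\frac12Z(n+1)t$, and let $t\to0$.
Then $\overline{a_2^{(0)}}$ grows like $\ln(1/t)$.
Each term of $a_2^{(2)}$ has three energy denominators, and its average is $O(t^{-2})$.
The left side of Eq.~(\ref{avg}) tends to one, although by Theorem~\ref{thm:main}(c) these points lie outside the lobe.
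The averaged boundary is therefore already inaccurate at first order in $t$.

\section{Conclusion}

We have derived a switching inequality for the Bose-Hubbard model in an arbitrary potential and used it to locate the edge of the disordered Mott phase.
For $t/U\le t_0$, in every dimension and at every filling, no potential within the disorder bound closes the gap before a uniform one does.
The gap of a large random sample is $E_{g/2}-\Delta$, and the boundary is the clean boundary displaced by $\Delta$.

The threshold $t_0$ comes from a cluster expansion. We have not evaluated it, and we expect the value given by this proof to be small.
Between $t_0$ and the tip of the clean lobe we have only the bounds of Theorem~\ref{thm:all}, and the exact equality remains open there.
We have also not studied the phase beyond the boundary.
That it is gapless, compressible and insulating rests on the arguments of Refs.~\cite{Fisher,Pollet,Gurarie}, which our proofs do not use.

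\appendix

\section{Linked-cluster coefficients $\Sigma_X$}

We prove Lemma~\ref{lem:cluster}.
Since $\chi$ has poles near $\mu_*$, we first bound $\Gamma$ on a circle around $\mu_*$ and then continue it inward.
The ground-state construction follows the method of Kirkwood and Thomas \cite{KT} in the form used by Yarotsky \cite{Yarotsky04}.

Give each bond $e$ of $\mathcal C$ its own complex hopping, $|t_e|\le\rho$.
Write $\mu_i=\mu_*+\zeta+w_i$ with complex $|w_i|\le1/12$.
Label basis states by $m_i=n_i-n$, and put $Q(m)=\sum_im_i$ and $K(m)=\frac12\sum_im_i^2$.
Only the finite-dimensional sectors $Q=0,\pm1$ are needed.
The atomic energy relative to $|0\rangle$ is
\begin{equation}
\varepsilon(m)=K(m)+\big(n-\tfrac12-\mu_*-\zeta\big)Q(m)-\sum_iw_im_i,\qquad\Big|\sum_iw_im_i\Big|\le\frac{K(m)}6 .
\end{equation}
For $Q=0$ this gives $\operatorname{Re}\varepsilon\ge5K/6$.
For $Q=\pm1$, the number $k=K+(n-\frac12-\mu_*)Q$ is a nonnegative integer with $|k-\frac12|\ge K/3$. Hence
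\begin{equation}
|\varepsilon(m)|\ge K(m)/6\qquad\text{if }|\zeta|=\tfrac12,\text{ or if }|\zeta|\le\tfrac12\text{ and }k\ge1. \label{denom}
\end{equation}

\emph{Ground state.}
The operators $b_m=\prod_{i:m_i\ne0}|m_i\rangle\langle0|_i$ commute, and a product of two vanishes if their supports overlap.
They satisfy $[\hat H_0,b_m]=\varepsilon(m)b_m$. Define
\[
S=\sum_{m\ne0,\ Q(m)=0}s_mb_m,\qquad\|s\|=\max_i\sum_{m:m_i\ne0}K(m)|s_m|,\qquad\tilde O=e^{-S}Oe^S .
\]
The vector $e^S|0\rangle$ is an eigenvector of $\hat H$ exactly when
\begin{equation}
s_m=-\varepsilon(m)^{-1}\langle m|\tilde H_1|0\rangle\qquad(m\neq0). \label{fixed}
\end{equation}

Let $O$ be $\hat a_i$, $\hat a_i^\dagger$ or $\hat a_i^\dagger\hat a_j+\hat a_j^\dagger\hat a_i$, let $Y$ be its support, and put $\omega_Y(m)=1+\sum_{i\in Y}|m_i|$.
In the $\ell^1$ norm of the occupation basis, $\|O|m\rangle\|_1\le C\omega_Y(m)$.
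Only the $b_{m'}$ that touch $Y$ contribute to $\tilde O$, with at most two on each side of $O$.
The weight $\omega_Y$ is submultiplicative, and $\omega_Y(m')\le4K(m')$ for $m'\ne0$.
For $\|s\|\le1$ we obtain the first of the bounds
\begin{equation}
\|\tilde O|m\rangle\|_1\le C\omega_Y(m),\qquad\sum_{e\text{ touching }m}\omega_e(m)\le4ZK(m). \label{local}
\end{equation}
The second follows from $|m_i|\le m_i^2$.

To bound the right side of Eq.~(\ref{fixed}), fix a site $i$ and expand the term of each bond $e$ in the $s_{m'}$.
A contribution with $m_i\ne0$ requires that $i$ lie in $e$ or in the support of one of the at most four factors $b_{m'}$.
The first case involves at most $Z$ bonds.
In the second case we sum over the other factors, which gives a constant.
We then sum over the bonds $e$ touching $m'$ using Eq.~(\ref{local}), and finally over $m'$ with $m'_i\neq0$.
Both cases give at most $C\rho$.
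The right side of Eq.~(\ref{fixed}) is thus a polynomial map of norm at most $C\rho$ on the unit ball.
By Cauchy's estimate it is a contraction on $\|s\|\le1/2$ for small $\rho$.
Its fixed point is analytic in $(t_e,w_i)$ and independent of $\zeta$. Let $E$ be the eigenvalue.

\emph{Susceptibility on the circle.}
We have $(\tilde H-E)|m\rangle=[\tilde H,b_m]|0\rangle$, and only bonds touching $m$ contribute to the commutator.
By Eq.~(\ref{local}),
\begin{equation}
\tilde H-E=\varepsilon+F,\qquad\|F|m\rangle\|_1\le C\rho K(m), \label{F}
\end{equation}
where $\varepsilon$ is diagonal and $F$ does not depend on $\zeta$.
For real parameters and small $\rho$, Gershgorin's theorem for the block $m\neq0$ shows that $E$ is the lowest eigenvalue with $Q=0$ and is simple.
The left null vector $\ell$ with $\ell_0=1$ solves $\ell_m=-\varepsilon(m)^{-1}\sum_{m'}\ell_{m'}F_{m'm}$ for $m\ne0$.
This is a contraction in the supremum norm, so $\ell$ is analytic and $|\ell_m|\le1$.
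Equation~(\ref{chi}) becomes
\begin{equation}
\chi_{ij}=\langle\ell|\,\tilde a_i(\varepsilon+F)^{-1}\widetilde{a_j^\dagger}+\widetilde{a_j^\dagger}(\varepsilon+F)^{-1}\tilde a_i\,|0\rangle .
\end{equation}
We use this formula, which is rational in $\zeta$, to define $\chi$ for complex parameters.
On $|\zeta|=1/2$, Eqs.~(\ref{denom}) and (\ref{F}) give $\|F\varepsilon^{-1}\|_1\le1/2$, and Eq.~(\ref{local}) gives $\|\tilde O\varepsilon^{-1}\|_1\le C$.
Hence $|\chi_{ij}|\le C$ on this circle, uniformly in $\mathcal C$. We now fix $\rho$.

Expand $\chi$ in the $t_e$, and group the monomials by the set $X$ of bonds that occur in them.
When all other hoppings vanish, $\chi$ is block diagonal, and each block depends only on its own component.
This is clear for real parameters near the center of the lobe and extends by analyticity.
So only connected $X$ occur, and each term is supported on $X$ and depends only on the parameters of $X$.
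The same is true for $\Gamma=\chi^{-1}$.

For $|t_e|\le\rho'\le\rho/2$, Cauchy's estimate bounds the entries of the term $X$ of $\chi$ by $C(2\rho'/\rho)^{|X|}$.
Counting connected sets as before Eq.~(\ref{sum}), we find $\|\chi-\diag(1/g)\|\le C\rho'$ for small $\rho'$.
The function $g$ is bounded, because $|\mu_i+1|\ge5/12$.
For a small fixed $\rho'$ we conclude that $\|\Gamma\|\le C$ on the circle.
There, each Taylor coefficient of $\Gamma$ of total order $q$ is at most $C\rho'^{-q}$.

\emph{Continuation into the disc.}
These coefficients have no poles in $|\zeta|\le1/2$.
To see this, let $\mu_*=n$.
The only states not covered by Eq.~(\ref{denom}) are those with $k=0$, which consist of a single extra particle. There is one for each site.
Block inversion with respect to these states gives $\chi=B_1P^{-1}B_2+B_3$, where $P$ is the Schur complement.
All four matrices are square and analytic on the closed disc.
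At zero hopping,
\[
P=\diag(n-\mu_i),\qquad B_1=B_2=\sqrt{n+1},\qquad B_3=\diag\frac n{\mu_i-n+1}.
\]
It follows that
\begin{equation}
\Gamma=(B_2+PB_1^{-1}B_3)^{-1}PB_1^{-1}.
\end{equation}
At zero hopping the bracket is diagonal, with entries $(\mu_i+1)/[\sqrt{n+1}\,(\mu_i-n+1)]\ne0$.
So $\Gamma$ is analytic on the closed disc for hoppings in some neighborhood of zero.
This neighborhood may depend on $\mathcal C$, which does not matter for the Taylor coefficients.
For $\mu_*=n-1$ the same argument applies to the single-hole states, and the entries of the bracket are $(\mu_i+1)/[\sqrt n\,(n-\mu_i)]$.

By the maximum principle the bounds $C\rho'^{-q}$ hold on the whole disc.
The series for $\Gamma$ therefore converges there for $|t_e|\le\rho'/2$, and the identity $\Gamma\chi=1$ extends from the circle to the disc.
Since $\chi_{ij}=\delta_{ij}/g(\mu_i)+t_{ij}/[g(\mu_i)g(\mu_j)]+\cdots$, the terms of $\Gamma$ of order zero and one are $\diag g-T_{\mathcal C}$.
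Let $\Sigma_X$ be the sum of the remaining monomials with bond set $X$, at $t_e=t$.
Its entries are at most $(C|t|)^{\max(2,|X|)}$ on the disc.
At $\zeta=0$ and $|w_i|\le1/24$, Cauchy's estimate in $w_k$ completes Eq.~(\ref{rX}).

\emph{The Mott criterion.}
Take real parameters with $t>0$ and $|w_i|\le1/24$.
If $\mathcal C$ is Mott at $\zeta=0$, then $\Gamma_{\mathcal C}=\chi^{-1}$ is positive definite.
Conversely, suppose $\Gamma_{\mathcal C}$ is positive definite at $\zeta=0$.
Move $\zeta$ along the real axis to $\zeta_0=n-\frac12-\mu_*$, the center of the lobe.
Between these endpoints each $g(\mu_i)$ increases by at least $c$, so by concavity it increases by at least $c|\zeta|$ along the way.
By the Schwarz lemma, $\sum_X\Sigma_X$ changes by at most $Ct^2|\zeta|$ in norm.
Thus $\Gamma_{\mathcal C}$ stays positive definite and $\chi$ is bounded on the segment.
At $\zeta_0$ we have $\varepsilon\ge5K/6$ in the sectors $Q=\pm1$, so $\lambda_\pm>0$ by Gershgorin's theorem.
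As $\chi$ is bounded, neither gap closes on the way back to $\zeta=0$. \qed

\section{Two-site coefficient $\Sigma_{\rm pair}$}

We prove Lemma~\ref{lem:pair}.
Put $p=n-\mu_1$ and $h=\mu_2-n+1$, and define
\[
\alpha=\tfrac12(p+h),\quad\beta=\tfrac12(p-h),\quad\kappa=t\sqrt{n(n+1)},\quad R=\sqrt{\alpha^2+\kappa^2},\quad r=R/\alpha .
\]
In the notation $|m_1,m_2\rangle$ of Appendix A, the states $|0,0\rangle$, $|1,-1\rangle$, $|1,0\rangle$ and $|0,-1\rangle$ have atomic energies $0$, $p+h$, $p$ and $h$.
All other states with $Q=0,\pm1$ have energy at least $1-O(t)$.
The hopping couples the first two states with amplitude $-\kappa$.
Degenerate perturbation theory in these three fixed, finite-dimensional sectors gives
\[
\Omega=\cos\vartheta\,|0,0\rangle+\sin\vartheta\,|1,-1\rangle+O(t),\qquad\tan2\vartheta=\kappa/\alpha,\qquad\lambda_\pm=R\pm\beta+O(t^2),
\]
uniformly for $p,h\in[c_1t,c_2t]$.
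Since $R\pm\beta\ge c_1t$, the pair is Mott.

The operators $\hat a_1^\dagger,\hat a_2^\dagger$ take $\Omega$ to $|1,0\rangle$ with leading amplitudes $\sqrt{n+1}\cos\vartheta$ and $\sqrt n\sin\vartheta$.
The operators $\hat a_1,\hat a_2$ take it to $|0,-1\rangle$ with leading amplitudes $\sqrt{n+1}\sin\vartheta$ and $\sqrt n\cos\vartheta$.
With $V=\diag(\sqrt{n+1},\sqrt n)$, Eq.~(\ref{chi}) reads
\begin{equation}
V^{-1}\chi V^{-1}=\Theta\begin{pmatrix}(R+\beta)^{-1}&0\\0&(R-\beta)^{-1}\end{pmatrix}\Theta+O(1),\qquad
\Theta=\begin{pmatrix}\cos\vartheta&\sin\vartheta\\\sin\vartheta&\cos\vartheta\end{pmatrix}.
\end{equation}
Here $\det\Theta=1/r$ is bounded away from zero, so the leading term has an inverse of order $t$. Therefore
\begin{equation}
V\Gamma V=r^2\begin{pmatrix}R+\beta/r&-\kappa\\-\kappa&R-\beta/r\end{pmatrix}+O(t^2).
\end{equation}
Equation~(\ref{g}) gives $(n+1)g(\mu_1)=\alpha+\beta+O(t^2)$ and $ng(\mu_2)=\alpha-\beta+O(t^2)$.
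Subtracting the mean-field matrix, we obtain
\begin{equation}
V\Sigma_{\rm pair}V=\begin{pmatrix}\alpha(r^3-1)+\beta(r-1)&-\kappa(r^2-1)\\-\kappa(r^2-1)&\alpha(r^3-1)-\beta(r-1)\end{pmatrix}+O(t^2).
\end{equation}
Because $|\beta|\le\alpha$, the lowest eigenvalue of the displayed matrix is at least
\begin{equation}
\alpha(r^3-r)-\kappa(r^2-1)=(r^2-1)(R-\kappa)=\frac{\kappa^2}{R+\kappa}\ge ct .
\end{equation}
For small $t$ this dominates the error term. \qed

\end{document}
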